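\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}

\begin{document}
\title{Disjoint Lagrangian spheres in irrational symplectic 6-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a closed symplectic 6-manifold contains infinitely many pairwise
disjoint Lagrangian 3-spheres whenever it carries spherical classes of Chern
number 1 and arbitrarily small positive area. The spheres are displaceable, with
energies tending to 0. Unless the minimal Chern number is 2, the hypothesis is
also necessary for the existence of Lagrangian spheres of arbitrarily small
displacement energy. As a corollary, there are infinitely many disjoint
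Lagrangian spheres for almost every K\"ahler class on a simply connected
K\"ahler 3-fold with $h^{1,1}\geq 3$ and indivisible canonical class, and on a
suitable blow-up of every symplectic 6-manifold.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Lagrangian spheres in dimension 6}

\subsection{Disjoint collections}
Let $(M,\omega)$ be a connected symplectic manifold without boundary. All
Lagrangian submanifolds will be closed and embedded.

A nodal degeneration of a projective manifold determines a collection of
disjoint Lagrangian spheres, one for each node. In real dimension 6, such
collections are the input for the conifold transitions of Smith, Thomas, and Yau
\cite{STY}. How large can a disjoint collection in a given $M$ be? The question
is posed in the introduction of \cite{Se}. For spheres of even dimension, the
intersection form bounds the size by the middle Betti number. For 3-spheres, the
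intersection form gives no bound.

Keating, Smith, and Wemyss recently constructed a compact symplectic 6-manifold
with infinitely many disjoint Lagrangian spheres \cite[Proposition 6.11]{KSW}.
We show that no special geometry is needed: a condition on the periods of
$\omega$ and $c_1$ already forces an infinite collection to exist.

\subsection{Periods}
Let $\Pi\subset H_2(M,\Z)$ be the image of the Hurewicz map. The \emph{minimal
Chern number} $N\geq 0$ is defined by
$$
c_1(\Pi)=N\Z\,.
$$
The areas of the spherical classes of Chern number 0 form a subgroup
$$
\Gamma=\{\,\omega(R)\ |\ R\in \Pi,\ c_1(R)=0\,\}\subset \R\,.
$$
We write $\operatorname{rk}\Gamma$ for the dimension of its $\Q$-span. If $M$ is
closed, $\Gamma$ is finitely generated, so $\operatorname{rk}\Gamma\geq 2$ if
and only if $\Gamma$ is dense in $\R$. For closed $M$, the two conditions
\begin{equation}\label{hyp}
N=1\,,\qquad \operatorname{rk}\Gamma\geq 2
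\end{equation}
therefore hold exactly when there are spherical classes with $c_1=1$ of
arbitrarily small positive area.

\subsection{Displacement energy}
The Hamiltonian vector field of a function $H$ is defined by
$\omega(X_H,\cdot)=dH$. The Hofer norm $\|\phi\|$ of a Hamiltonian
diffeomorphism is the infimum of
$$
\int_0^1(\max H_t-\min H_t)\,dt
$$
over compactly supported Hamiltonians generating $\phi$. The \emph{displacement
energy} of a Lagrangian $L$ is
$$
e(L)=\inf\{\,\|\phi\|\ |\ \phi(L)\cap L=\emptyset\,\}\,.
$$
If $e(L)$ is finite, $L$ is \emph{displaceable}.

\subsection{Existence and classification}
Our main result holds for both closed and open manifolds.

\begin{Theorem}\label{main}
Let $(M,\omega)$ be a symplectic 6-manifold with $N=1$ and
$\operatorname{rk}\Gamma\geq 2$. Then $M$ contains an infinite sequence
$L_1,L_2,\dots$ of pairwise disjoint Lagrangian submanifolds diffeomorphic to
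$S^3$. Each is displaceable, and $e(L_j)\to 0$.
\end{Theorem}

In a closed manifold, every Lagrangian has positive displacement energy
\cite{Ch}. After passing to a subsequence, no two of the $L_j$ are then related
by a symplectomorphism of $M$.

Floer theory provides a converse for all values of $N$ but one.

\begin{Theorem}\label{class}
Let $(M,\omega)$ be a closed symplectic 6-manifold with $N\neq 2$. The following
are equivalent:
\begin{enumerate}
\item[(i)] $M$ contains Lagrangian 3-spheres of arbitrarily small displacement
energy,
\item[(ii)] $M$ contains an infinite sequence of pairwise disjoint Lagrangian
3-spheres with displacement energies tending to $0$,
\item[(iii)] $N=1$ and $\Gamma$ is dense in $\R$.
\end{enumerate}
\end{Theorem}

Theorem \ref{main} applies to almost every K\"ahler class on 51 of the 52
families of Fano 3-folds of Picard rank at least 3. It also applies to many
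3-folds with ample canonical class. See Section \ref{s_ex}.

\subsection{Earlier work}
Upper bounds for disjoint collections are known in two settings. Seidel
\cite{Se} bounds the number of disjoint Lagrangian spheres in a Liouville
manifold with a dilation. In a closed monotone manifold with semisimple quantum
cohomology, the number of disjoint monotone Lagrangians with nonzero Floer
cohomology is bounded \cite{EP}.

The closest result to Theorem \ref{main} is the example of \cite{KSW}. It is
built from fibrations over a 2-torus whose monodromies have irrational flux. The
flux keeps matching spheres disjoint even where their paths cross in the base.
The same mechanism keeps the surfaces of Proposition \ref{Psurf} below embedded.
Irrational translations also produce infinite packings by Lagrangian tori, see
for example \cite{BK}.

The standard displaceable Lagrangian 3-sphere is the graph of the Hopf map in
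$\C^2\times\bP^1$, see \cite{ALP,BC}. Displacement energies of Lagrangian
3-spheres are estimated in \cite{Sun}. Our spheres are also Hopf bundles. They
are obtained from a form of the circle bundle construction of Biran and
Cieliebak \cite{B,BC}, applied to a symplectic hypersurface which is
\emph{open}. Open hypersurfaces satisfy Gromov's $h$-principle \cite{Gr,EM}.
What is new here is a single open hypersurface which embeds whenever
\eqref{hyp} holds and which has infinitely many disjoint Lagrangian spheres in
every neighborhood.

\subsection{Plan of the paper}
In Section 2, we define an open symplectic 4-manifold $V$ and a line bundle over
$V$. Theorem \ref{main} is reduced there to three Propositions, which are proven
in Section 3. The proof of Theorem \ref{main} uses no holomorphic curves.

Theorem \ref{class} is proven in Section 4.1. Examples are given in Section 4.2,
and higher dimensions are treated in Section 4.3. The cases left open are listed
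in Section 4.4.

\section{Circle bundles}

\subsection{Data}
Let $Y_{g,\ell}$ be the circle bundle of Euler number $\ell$ over the closed
oriented surface of genus $g$. Since $Y_{0,1}=S^3$, Theorem \ref{main} is a
special case of the following result.

\begin{Theorem}\label{gen}
Let $(M,\omega)$ be a symplectic 6-manifold with
$\operatorname{rk}\Gamma\geq2$. Let $g\geq 0$, and let $\ell\in c_1(\Pi)$ be
positive. Then $M$ contains an infinite sequence of pairwise disjoint
displaceable Lagrangians diffeomorphic to $Y_{g,\ell}$, with displacement
energies tending to $0$.
\end{Theorem}

Under these hypotheses, we may choose classes $C,R_1,R_2\in\Pi$ with
$$
c_1(C)=\ell\,,\qquad c_1(R_1)=c_1(R_2)=0
$$
for which the numbers $p_i=-\omega(R_i)$ satisfy
$$
p_1>0>p_2\,,\qquad p_1/p_2\notin\Q\,.
$$
No condition is placed on the area of $C$. We set
$$
t_0=\omega(C)\,,\qquad h=|t_0|+p_1+|p_2|+1\,.
$$

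\subsection{The 4-manifold $V$}

\subsubsection{The disc bundle}
Let $S$ be a closed oriented surface of genus $g$. Decompose $S$ as
$$
S=S_-\cup A\cup S_+\,,\qquad A=[0,7]\times\R/\Z\,,
$$
where $S_-$ has genus $g$ and boundary $\{0\}\times \R/\Z$, and $S_+$ is a disc
with boundary $\{7\}\times\R/\Z$. Let $(s,\theta)$ be oriented coordinates on
the annulus $A$, extended slightly beyond $A$.

Let $\chi:S\to[0,1]$ be a smooth function which depends only on $s$ in $A$,
equals $0$ on $S_-$ and for $s\leq 5$, and equals $1$ on $S_+$ and for $s\geq6$.
The 2-form
$$
F=d\chi\wedge d\theta
$$
is supported in $5\leq s\leq 6$ and has integral 1 over $S$.

Write covectors over $A$ as $\sigma\,ds+a\,d\theta$. The canonical symplectic
form of $T^*S$ is then
$$
\Omega_0=d\sigma\wedge ds+da\wedge d\theta\,.
$$
Choose a compact convex domain $\Delta$ with smooth boundary in the
$(\sigma,a)$-plane satisfying
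$$
[-1,1]\times[-4h,4h]\ \subset\ \Delta\ \subset\ [-1,1]\times\R\,.
$$
Let $Z\subset T^*S$ be a smooth compact disc bundle with star-shaped fibers
which equals $A\times\Delta$ over $A$.

\subsubsection{Bands}
For $i=1,2$, consider the \emph{band}
$$
B_i=\{\,(s,\sigma,\theta,a)\ |\ 2i-1\leq s\leq 2i,\ \ 1\leq\sigma\leq 2,\ \
\theta\in\R/\Z,\ \ |a|\leq 3h\,\}\,.
$$
We attach the two ends of $B_i$ to $\partial Z$ by
\begin{equation}\label{glue}
(s,1,\theta,a)\mapsto(s,1,\theta,a)\,,\qquad
(s,2,\theta,a)\mapsto(s,-1,\theta,a+p_i)\,.
\end{equation}
A path which leaves $Z$ at $\sigma=1$ and crosses $B_i$ with $a$ constant
returns to $Z$ at $\sigma=-1$ with $a$ increased by $p_i$.

Let $V$ be the interior of $Z\cup B_1\cup B_2$. The maps \eqref{glue} are
restrictions of translations, which we use as the changes of coordinates. Hence,
$\Omega_0$ extends over the bands by the same formula. We pull $F$ back to $Z$
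and extend it by 0 over the bands. For $t\in\R$, define
$$
\Omega_t=\Omega_0+tF\,.
$$
Over $A$, we have
\begin{equation}\label{Omt}
\Omega_t=d\sigma\wedge ds+d(a+t\chi)\wedge d\theta\,,
\end{equation}
and the same formula holds on the bands with $\chi=0$. Every $\Omega_t$ is
therefore symplectic.

\subsubsection{Topology}\label{s_top}
Each band is a round 1-handle $S^1\times D^1\times D^2$, and so is the union of
a 1-handle and a 2-handle. Thus $V$ is the interior of a compact handlebody with
handles of index at most 2. In particular, $V$ has a compact 2-dimensional
\emph{core} $K$: the identity of $V$ is isotopic, through embeddings, to an
embedding into any given neighborhood of $K$.

Let $s_i=2i-\frac12$. In the slice $s=s_i$, consider the loop which crosses
$B_i$ at $a=0$ with $\sigma$ increasing, and returns along the segment in
$\Delta$ from $(-1,p_i)$ to $(1,0)$. The product of this loop with the
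$\theta$-circle is an oriented torus $T_i\subset V$.

Up to homotopy, $V$ is the union of $S$ and the two tori, with $T_i$ glued to
$S$ along the circle $s=s_i$. Hence $H_1(V,\Z)$ is free, and $H_2(V,\Z)$ has
basis $[S],[T_1],[T_2]$. Classes in $H^2(V,\Z)$ and $H^2(V,\R)$ are determined
by their values on this basis. From the definitions,
\begin{equation}\label{per}
\int_S\Omega_t=t\,,\qquad \int_{T_i}\Omega_t=-p_i\,,\qquad
\int_SF=1\,,\qquad\int_{T_i}F=0\,.
\end{equation}

The tangent planes to the cotangent fibers extend over the bands as the span of
$\partial_\sigma$ and $\partial_a$. They form an oriented subbundle of $TV$
which is Lagrangian for every $\Omega_t$. Therefore,
\begin{equation}\label{c1V}
c_1(TV,\Omega_t)=0\,.
\end{equation}

\subsection{The line bundle}
We define a principal $\R/\Z$-bundle over $V$ with a connection form $\alpha$ by
two charts. The first chart consists of the bands and the part of $V$ over
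$S\setminus S_+$. The second is the part of $V$ over $S_+\cup\{s>6\}$. With
fiber coordinates $\tau$ and $\tau'$, we set
$$
\alpha=d\tau-\ell\chi\,d\theta\qquad\text{and}\qquad\alpha=d\tau'
$$
respectively, where $\tau'=\tau-\ell\theta$ on the overlap $6<s<7$. Then
$d\alpha=-\ell F$. The associated Hermitian line bundle $\Lambda\to V$ has
$$
c_1(\Lambda)=\ell\,[F]\,.
$$

Let $z=x+iy$ be the fiber coordinate of $\Lambda$ in either chart, and let
$\rho=\pi|z|^2$. The closed 2-form
$$
\widehat\Omega=\Omega_{t_0}+d(\rho\,\alpha)
$$
is smooth on the total space of $\Lambda$ and symplectic near the zero section.
The zero section is $(V,\Omega_{t_0})$, with symplectic normal bundle $\Lambda$.
Over a neighborhood of $S_-\cup S_+$, the form is a product,
\begin{equation}\label{prod}
\widehat\Omega=\Omega_0+dx\wedge dy\,.
\end{equation}
For $c>0$, the restriction of $\widehat\Omega$ to the level set $\rho=c$ is
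pulled back from $V$:
\begin{equation}\label{level}
\widehat\Omega\big|_{\rho=c}=\Omega_{t_0}+c\,d\alpha=\Omega_{t_0-\ell c}\,.
\end{equation}

\subsection{The Lagrangians}\label{s_lag}
By \eqref{level}, a Lagrangian surface for $\Omega_{t_0-\ell c}$ lifts to a
Lagrangian in the level set $\rho=c$. We will find such surfaces for infinitely
many small $c$. Let
$$
\mathcal{B}=\{\,k_1p_1+k_2p_2\ |\ k_1,k_2\in\Z_{\geq0}\,\}\ \cap\ (t_0-1,t_0)\,.
$$
The multiples $k_1p_1$, with $k_1$ larger than any given bound, are dense modulo
$p_2$. Since $p_1>0>p_2$, the set $\mathcal B$ is dense in $(t_0-1,t_0)$.

\begin{Proposition}\label{Psurf}
There is a compact set $V_0\subset V$ containing, for every $b\in\mathcal B$, a
closed embedded oriented surface $\Sigma_b$ with the following properties:
\begin{enumerate}
\item[(i)] $\Sigma_b$ is Lagrangian for $\Omega_b$,
\item[(ii)] $\Sigma_b$ equals the zero section over a neighborhood of
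$S_-\cup S_+$ and is the union of $S_-$, $S_+$, and an annulus joining them,
\item[(iii)] $\int_{\Sigma_b}F=1$.
\end{enumerate}
\end{Proposition}

\begin{Proposition}\label{Pemb}
There is a symplectic embedding $(V,\Omega_{t_0})\to(M,\omega)$ with normal
bundle isomorphic to $\Lambda$.
\end{Proposition}

Let $V'\subset V$ be a relatively compact open neighborhood of $V_0$. By
Proposition \ref{Pemb} and the symplectic neighborhood theorem, there is an
$\epsilon>0$ for which
$$
U=\{\rho<\epsilon\}\subset\Lambda|_{V'}\,,
$$
with the form $\widehat\Omega$, is symplectomorphic to an open subset of $M$. We
identify $U$ with its image.

For $b\in\mathcal B$, let $\rho_b=(t_0-b)/\ell$. If $\rho_b<\epsilon$, define
$$
L_b=\{\rho=\rho_b\}\cap\Lambda|_{\Sigma_b}\ \subset\ M\,.
$$
By \eqref{level} and Proposition \ref{Psurf}, $L_b$ is Lagrangian. It is the
circle bundle of a line bundle of degree $\ell$ over a surface of genus $g$, so
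$L_b\cong Y_{g,\ell}$. Distinct $L_b$ lie in distinct level sets of $\rho$ and
are therefore disjoint.

\begin{Proposition}\label{Pdisp}
There is a constant $c_0$ for which
$$
e(L_b)\leq c_0\sqrt{\rho_b}
$$
holds for all $b\in\mathcal B$ sufficiently close to $t_0$.
\end{Proposition}

Theorem \ref{gen}, and with it Theorem \ref{main}, follows by letting $b$ run
through a sequence in $\mathcal B$ increasing to $t_0$.

\section{Proofs of Propositions 1, 2, and 3}

\subsection{Proof of Proposition 1}

\subsubsection{Levels}
Write $b=k_1p_1+k_2p_2$ and $m=k_1+k_2$. We order the $m$ summands as
$p_{i_1},\dots,p_{i_m}$, with partial sums
$$
b_0=0\,,\qquad b_j=b_{j-1}+p_{i_j}\,,\qquad b_m=b\,,
$$
by the following rule. While summands of both kinds remain, add $p_2$ if the
current sum is nonnegative, and add $p_1$ otherwise. During this stage, the
partial sums lie in $[p_2,p_1]$. Once one kind is exhausted, the partial sums
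move monotonically to $b$. Since $|b|<|t_0|+1$, we obtain
$$
|b_j|\leq h\qquad\text{for all } j\,.
$$
For $j<j'$, the difference $b_{j'}-b_j$ is a nontrivial integral combination of
$p_1$ and $p_2$. Hence, the $b_j$ are \emph{pairwise distinct}.

\subsubsection{The path}
Consider the rectangle $[0,5]\times[-1,1]$ in the $(s,\sigma)$-plane. We call
$$
(0,0),\ (s_1,-1),\ (s_2,-1)\qquad\text{and}\qquad(5,0),\ (s_1,1),\ (s_2,1)
$$
the \emph{entrances} and the \emph{exits} respectively. For each entrance and
each exit, fix a smooth embedded arc joining them. We require the arc to meet
the boundary of the rectangle only at its endpoints, and to be straight and
perpendicular to the boundary near them. These nine arcs are independent of $b$.

The bands and the part of $V$ over $A$ together form the product of the
$\theta$-circle with a 3-manifold having coordinates $(s,\sigma,a)$. We
construct a path $\gamma$ in this 3-manifold from three kinds of pieces.
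\begin{enumerate}
\item[(a)] For $0\leq j\leq m$, let $\gamma_j$ be one of the nine arcs, placed
at the level $a=b_j$. Its entrance is $(0,0)$ if $j=0$, and $(s_{i_j},-1)$
otherwise. Its exit is $(5,0)$ if $j=m$, and $(s_{i_{j+1}},1)$ otherwise.
\item[(b)] For $1\leq j\leq m$, take the segment
$$
s=s_{i_j}\,,\qquad 1\leq\sigma\leq2\,,\qquad a=b_{j-1}
$$
in the band $B_{i_j}$. By \eqref{glue}, it joins the exit of $\gamma_{j-1}$ to
the entrance of $\gamma_j$.
\item[(c)] Continue from the exit of $\gamma_m$ along
$$
5\leq s\leq7\,,\qquad\sigma=0\,,\qquad a=b\,(1-\chi(s))\,.
$$
\end{enumerate}
The pieces join smoothly. The arcs (a) are disjoint from one another because the
$b_j$ are distinct, and the same holds for the segments (b). Pieces of different
kinds meet only at the junctions. Hence, $\gamma$ is embedded. Near $s=0$ and
for $s\geq 6$, it is the line $\sigma=a=0$.

\subsubsection{The surface}
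Define
$$
\Sigma_b=S_-\ \cup\ (\gamma\times\R/\Z)\ \cup\ S_+\,.
$$
Property (ii) holds by construction. The form $F$ vanishes except over the piece
(c), which is a graph over $5\leq s\leq 7$. Property (iii) follows.

By \eqref{Omt},
$$
\Omega_b(\dot\gamma,\partial_\theta)=d(a+b\chi)(\dot\gamma)\,.
$$
The function $a+b\chi$ is constant on each piece of $\gamma$, so the annulus
$\gamma\times\R/\Z$ is Lagrangian for $\Omega_b$. The surfaces $S_\pm$ lie in
the zero section, in a region where $\Omega_b=\Omega_0$. Property (i) is proven.

Finally, all the paths $\gamma$ lie in the union of the following compact sets:
the products of the nine arcs with $\{|a|\leq h\}$, the sets
$\{s=s_i,\ |a|\leq h\}$ in the bands $B_i$, and
$\{5\leq s\leq7,\ \sigma=0,\ |a|\leq h\}$. Since $h+|p_i|<3h$, these sets meet
$\partial Z$ only in the interiors of the attaching regions. Their products with
the $\theta$-circle, together with $S_-$ and $S_+$, form the required compact
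set $V_0\subset V$. \qed

\subsection{Proof of Proposition 2}\label{s_emb}

\subsubsection{The $h$-principle}
We use Gromov's embedding theorem for open symplectic manifolds
\cite[Section 3.4.2]{Gr}. See \cite[Theorem 12.1.1]{EM} and also
\cite[Theorem 3.1]{EOY}. Embeddings here are not required to be proper.

\begin{quote}
\emph{Let $(W,\Omega)$ be a connected noncompact symplectic manifold with
$\dim W\leq\dim M-2$. Let $f_0:W\to M$ be a smooth embedding with
$f_0^*[\omega]=[\Omega]$. Suppose $df_0$ is homotopic, through fiberwise
injective bundle maps covering $f_0$, to a bundle map which preserves the
symplectic forms. Then $f_0$ is isotopic to an embedding $\iota$ with
$\iota^*\omega=\Omega$.}
\end{quote}

\subsubsection{Formal data}
In the homotopy model $S\cup T_1\cup T_2$ of Section \ref{s_top}, choose a small
open disc in each of the three surfaces, away from the gluing circles.
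Collapsing the complement of the discs gives a map $V\to S^2\vee S^2\vee S^2$.
We compose with spheres representing $C$, $R_1$, and $R_2$ to obtain a map
$f:V\to M$ with
$$
f_*[S]=C\,,\qquad f_*[T_i]=R_i\,.
$$
By \eqref{per} and \eqref{c1V},
$$
f^*[\omega]=[\Omega_{t_0}]\,,\qquad c_1(f^*TM)=\ell\,[F]=c_1(TV\oplus\Lambda)\,.
$$
Symplectic vector bundles over a 2-complex are classified by rank and first
Chern class. Hence,
\begin{equation}\label{split}
f^*TM\cong TV\oplus\Lambda\,.
\end{equation}
The first summand gives a fiberwise injective bundle map $\Phi:TV\to TM$ which
covers $f$ and preserves the symplectic forms.

\subsubsection{Embedding}
By the Smale-Hirsch theorem \cite{Hi}, every fiberwise injective bundle map
$TV\to TM$ is homotopic, through such maps, to the differential of an immersion.
Let $f_1$ be an immersion obtained in this way from $\Phi$. Since $2+2<6$, we
may perturb $f_1$ to be injective on the core $K$. Then $f_1$ embeds a
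neighborhood of $K$. Compressing $V$ into this neighborhood by an isotopy, we
obtain an embedding $f_0:V\to M$ whose differential is homotopic to $\Phi$
through fiberwise injective bundle maps.

The latter homotopy covers a homotopy from $f_0$ to $f$. We transport it back
along the paths traced by the points of $V$, using a connection on $TM$ which
preserves $\omega$. The result is a homotopy which covers $f_0$ throughout and
ends at a bundle map preserving the symplectic forms.

Gromov's theorem now yields a symplectic embedding
$\iota:(V,\Omega_{t_0})\to(M,\omega)$ homotopic to $f$. Its normal bundle has
first Chern class
$$
c_1(f^*TM)-c_1(TV)=c_1(\Lambda)
$$
and is therefore isomorphic to $\Lambda$. \qed

\subsection{Proof of Proposition 3}\label{s_disp}
We displace $L_b$ in two steps. A flow of arbitrarily small energy moves $L_b$
off itself except along finitely many fibers. These circles are then translated
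in the $z$-plane.

\subsubsection{Fixed choices}
Let $S'=S_-\sqcup S_+$, with a Riemannian metric. Denote points of $T^*S'$ by
$(q,\xi)$. For some $\delta>0$, the set $U$ contains
$$
O=\{\,(q,\xi,z)\ |\ q\in S',\ \ |\xi|<\delta,\ \ |z|<\delta\,\}\,,
$$
on which the symplectic form is the product \eqref{prod}. Let
$r=\sqrt{\rho_b/\pi}$. The part of $L_b$ over $S'$ is
\begin{equation}\label{Lcap}
\xi=0\,,\qquad|z|=r\,.
\end{equation}
Let $L_b^{\mathrm{mid}}$ be the compact part of $L_b$ over the annulus
$\gamma\times\R/\Z$.

We make the following choices, all independent of $b$:
\begin{enumerate}
\item[(a)] a Morse function $G$ on $S'$ which equals $s$ near $\partial S'$,
with $G<0$ on the interior of $S_-$ and $G>7$ on the interior of $S_+$,
\item[(b)] a function $\zeta:S'\to[0,1]$, compactly supported in the interior
and equal to 1 near the critical points of $G$,
\item[(c)] a constant $\kappa>0$ with $|d\zeta|\leq\kappa|dG|$,
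\item[(d)] a function $u=k\circ G$, where $k:\R\to\R$ is nondecreasing, vanishes
near $[0,7]$, and has derivative 1 on $G(\operatorname{supp}\zeta)$.
\end{enumerate}
The function $u$ is compactly supported in the interior of $S'$. We have
$du=w\,dG$, where $w\geq0$ everywhere and $w=1$ on $\operatorname{supp}\zeta$.

\subsubsection{Two flows}
Extend $G$ to $\Sigma_b$ by a function of the parameter of $\gamma$ which has
positive derivative and equals $s$ near both ends. The extension has no critical
points on the annulus. Pull it back to $L_b$, and extend further to a compactly
supported function $G_b$ on $M$ which equals $G(q)$ near the set \eqref{Lcap}.
Let $\phi^\eta$ be the Hamiltonian flow of $G_b$. For small $\eta$, it acts on
\eqref{Lcap} by
$$
\phi^\eta(q,0,z)=(q,\ \eta\,dG,\ z)\,.
$$
Since $L_b$ is Lagrangian, $X_{G_b}$ is tangent to $L_b$ exactly at the critical
points of $G_b|_{L_b}$. There are none on $L_b^{\mathrm{mid}}$. By compactness,
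\begin{equation}\label{mid}
\phi^\eta(L_b^{\mathrm{mid}})\cap L_b=\emptyset
\end{equation}
for all sufficiently small $\eta>0$.

The second Hamiltonian is defined on $O$ by
$$
H=3r\big(\zeta(q)\,y+2\kappa r\,u(q)\big)\,.
$$
Since $H$ depends only on $q$ and $y$, its flow is linear in time. The time-1
map is
\begin{equation}\label{psi}
(q,\xi,x,y)\mapsto\big(q,\ \xi+3r(y\,d\zeta+2\kappa r\,w\,dG),\ x+3r\zeta,\ y\big)\,.
\end{equation}
Multiply $H$ by a fixed cut-off function of $(|\xi|,|z|)$ which equals 1 for
$|\xi|,|z|\leq\delta/2$ and is supported in $|\xi|,|z|<\delta$. The product
extends by zero to $M$. Let $\psi$ be its time-1 map. There is a constant
$c_0$, independent of $b$, with
$$
\|\psi\|\leq c_0\sqrt{\rho_b}\,.
$$
If $r$ and $\eta$ are small, the trajectories which start on the image of
\eqref{Lcap} under $\phi^\eta$ stay where the cut-off equals 1. On this image,
$\psi$ is therefore given by \eqref{psi}.

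\subsubsection{Displacement}
We claim $\psi\phi^\eta(L_b)\cap L_b=\emptyset$ for all sufficiently small
$\eta>0$.

The support of $\psi$ is a compact set disjoint from $L_b^{\mathrm{mid}}$. For
small $\eta$, the map $\psi$ fixes $\phi^\eta(L_b^{\mathrm{mid}})$ pointwise,
and \eqref{mid} applies.

A point $(q,0,x,y)$ of \eqref{Lcap} is sent to $(q,\xi,x+3r\zeta,y)$, where
$$
\xi=\eta\,dG+3r\,(y\,d\zeta+2\kappa r\,w\,dG)\,.
$$
If $q$ is a critical point of $G$, then $\zeta(q)=1$ and $x+3r\geq2r$. The image
does not satisfy $|z|=r$. Suppose $q$ is not a critical point. On
$\operatorname{supp}\zeta$, the bound $|y|\leq r$ gives
$$
\langle\, y\,d\zeta+2\kappa r\,w\,dG,\ dG\,\rangle\ \geq\
(-\kappa r+2\kappa r)\,|dG|^2\ \geq\ 0\,.
$$
Off $\operatorname{supp}\zeta$, the left side is nonnegative because $w\geq 0$.
Hence,
$$
\langle\xi,dG\rangle\geq\eta\,|dG|^2>0\,,
$$
and the image does not satisfy $\xi=0$. The claim is proven.

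We conclude
$$
e(L_b)\leq\|\psi\|+\eta\,(\max G_b-\min G_b)\,.
$$
Proposition \ref{Pdisp} follows by letting $\eta\to0$ with $b$ fixed. \qed

\medskip
The proofs of Theorems \ref{main} and \ref{gen} are complete.

\section{Properties of the spheres}

\subsection{Necessity}
We use two results of Fukaya, Oh, Ohta, and Ono. Let $\mathsf R$ be the Novikov
ring of series
$$
\sum_i a_i\,T^{\lambda_i}\,\mathsf e^{\,n_i}\,,\qquad
a_i\in\Q\,,\quad n_i\in\Z\,,\quad 0\leq\lambda_i\to\infty\,,
$$
graded by $\deg T=0$ and $\deg\mathsf e=2$. Let $L$ be a spin Lagrangian in a
closed symplectic manifold, with Maslov class $\mu$.
\begin{enumerate}
\item[(F1)] The module $H^*(L,\mathsf R)$ is a filtered $A_\infty$-algebra with
unit $1$. The operation $\mathfrak m_k$ has degree $2-k$ and takes the form
$$
\mathfrak m_k=\sum_{\beta\in\pi_2(M,L)}
\mathfrak m_{k,\beta}\,T^{\omega(\beta)}\,\mathsf e^{\,\mu(\beta)/2}\,.
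$$
Only classes of positive area contribute to $\mathfrak m_0$ and
$\mathfrak m_1$. See \cite[Theorem A]{FOOO1}.
\item[(F2)] If $\mathfrak m_0$ is a multiple of the unit, then
$\mathfrak m_1^2=0$. If also $\phi(L)\cap L=\emptyset$ for a Hamiltonian
diffeomorphism $\phi$, the cohomology of $\mathfrak m_1$ is annihilated by
$T^{\|\phi\|}$. See \cite[Theorem J]{FOOO1} and \cite{FOOO2}.
\end{enumerate}
The following consequence is a standard degree count. Related estimates for
3-spheres appear in \cite{Sun}.

\begin{Proposition}\label{Pnec}
Let $L$ be a Lagrangian 3-sphere in a closed symplectic 6-manifold, and let
$\phi$ be a Hamiltonian diffeomorphism displacing $L$. There is a class
$\beta\in\Pi$ with
$$
c_1(\beta)=2\,,\qquad0<\omega(\beta)\leq\|\phi\|\,.
$$
\end{Proposition}

\begin{proof}
The module $H^*(L,\mathsf R)$ is free on $1$ and a class $v$ of degree 3. Every
element of even degree is a multiple of the unit. In particular, $\mathfrak m_0$
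is such a multiple, and (F2) applies. We have $\mathfrak m_1(1)=0$ by unitality.
Since $\mathfrak m_1(v)$ has degree 4,
$$
\mathfrak m_1(v)=\nu\cdot1\,,\qquad
\nu=\sum_{\mu(\beta)=4}n_\beta\,T^{\omega(\beta)}\,\mathsf e^{\,2}\,,
\qquad n_\beta\in\Q\,.
$$
By (F2), $T^{\|\phi\|}$ is a multiple of $\nu$ in $\mathsf R$. Hence, some
$\beta$ with $n_\beta\neq0$ satisfies $0<\omega(\beta)\leq\|\phi\|$. Since $L$
is 2-connected, $\beta$ comes from $\pi_2(M)$, and $\mu(\beta)=2c_1(\beta)$.
\end{proof}

We now prove Theorem \ref{class}. Condition (iii) implies (ii) by Theorem
\ref{main}, and (ii) clearly implies (i). Assume (i). By Proposition
\ref{Pnec}, there are classes $\beta_j\in\Pi$ with $c_1(\beta_j)=2$ whose areas
decrease strictly to 0. Then $N$ divides 2, so $N=1$. The numbers
$\omega(\beta_j-\beta_{j+1})$ are positive elements of $\Gamma$ tending to 0, so
$\Gamma$ is dense. \qed

\subsection{Examples}\label{s_ex}

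\subsubsection{K\"ahler 3-folds}

\begin{Corollary}\label{CK}
Let $X$ be a simply connected compact K\"ahler 3-fold with $h^{1,1}(X)\geq3$ and
$c_1(X)$ indivisible in $H^2(X,\Z)$. Let $\omega$ be a K\"ahler form whose class
lies in no rational 2-plane of $H^2(X,\R)$ containing $c_1(X)$. Then
$(X,\omega)$ contains infinitely many pairwise disjoint displaceable Lagrangian
3-spheres. The excluded classes have measure zero in the K\"ahler cone.
\end{Corollary}

\begin{proof}
Since $X$ is simply connected, $\Pi=H_2(X,\Z)$, and indivisibility gives $N=1$.
If $\operatorname{rk}\Gamma\leq1$, the restriction of $[\omega]$ to the kernel
of $c_1$ is a real multiple of a rational functional. Then $[\omega]$ lies in
the real span of $c_1$ and one rational class. There are countably many such
spans, and the K\"ahler cone has dimension at least 3.
\end{proof}

There are 52 families of Fano 3-folds of Picard rank at least 3 \cite{MM}. The
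first Chern class is indivisible for all of them except
$\bP^1\times\bP^1\times\bP^1$, so Corollary \ref{CK} applies to the other 51.

For a toric example, let $\mathbf F_1$ be the blow-up of $\bP^2$ at a point, and
let $X=\mathbf F_1\times\bP^1$. Let $\lambda_0$, $\lambda_1$, and $\lambda_2$ be
the areas of the exceptional curve, the ruling of $\mathbf F_1$, and the second
factor. These curves have Chern numbers 1, 2, and 2. Theorem \ref{main} applies
whenever
$$
\lambda_1-2\lambda_0\qquad\text{and}\qquad\lambda_2-2\lambda_0
$$
are linearly independent over $\Q$.

No positivity of $c_1$ is required. Let $X$ be a nonsingular hypersurface of
tridegree $(3,3,4)$ in $\bP^1\times\bP^1\times\bP^2$. By the Lefschetz theorem,
$X$ is simply connected with $H^2(X,\Z)=\Z^3$. The canonical class
$\mathcal O(1,1,1)$ is ample and indivisible, and Corollary \ref{CK} applies.

\subsubsection{Blow-ups}

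\begin{Corollary}
Every symplectic 6-manifold contains infinitely many pairwise disjoint
Lagrangian 3-spheres after three suitable symplectic blow-ups, all performed
inside an arbitrarily small ball.
\end{Corollary}

\begin{proof}
Blow up two points. Let $E_1$ and $E_2$ be the classes of lines in the two
exceptional planes. Both have Chern number 2. Next, blow up a line in the first
plane. The class $C$ of a fiber of the new exceptional divisor has Chern number
1. By general position, $E_1$ and $E_2$ are represented by smooth spheres
disjoint from the line. They therefore keep their areas and Chern numbers if the
last blow-up is small. Choose the three sizes to be linearly independent over
$\Q$. The classes $C$, $E_1-2C$, and $E_2-2C$ then verify \eqref{hyp}.
\end{proof}

\subsection{Higher dimensions}

\begin{Theorem}
Let $(M,\omega)$ have dimension $2n>6$ and $\operatorname{rk}\Gamma\geq2$. Let
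$g\geq0$, let $\ell\in c_1(\Pi)$ be positive, and let $Q$ be a closed connected
$(n-3)$-manifold with $TQ\otimes\C$ trivial. Then $M$ contains an infinite
sequence of pairwise disjoint Lagrangians diffeomorphic to $Y_{g,\ell}\times Q$,
with displacement energies tending to $0$.
\end{Theorem}

\begin{proof}
Let $D^*Q$ be the open unit disc bundle in $T^*Q$. Its tangent bundle is trivial
as a symplectic vector bundle, and its symplectic form is exact. We repeat
Section \ref{s_emb} for $W=V\times D^*Q$ and the composition of $f$ with the
projection to $V$. In place of \eqref{split}, we have
$$
f^*TM\cong TV\oplus\C^{n-3}\oplus\Lambda\,,
$$
which pulls back to $TW\oplus\Lambda$. The core $K\times Q$ has dimension $n-1$,
so a generic immersion into $M$ is injective on it. We obtain a symplectic
embedding of $W$ with normal bundle $\Lambda$.

For small $\epsilon$, the product of $U$ with a neighborhood of the zero section
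of $T^*Q$ now embeds in $M$. It contains the disjoint Lagrangians $L_b\times Q$.
These are displaced by the Hamiltonians of Section \ref{s_disp}, chosen with
support in $U$ and multiplied by a fixed cut-off function on $T^*Q$ equal to 1
near $Q$.
\end{proof}

In particular, \eqref{hyp} yields infinitely many disjoint simply connected
Lagrangians $S^3\times S^{n-3}$ for every $n\geq5$.

\subsection{Questions}
Theorem \ref{class} leaves out the case $N=2$, which includes
$\bP^1\times\bP^1\times\bP^1$. When $N=2$ and $\Gamma$ is dense, Theorem
\ref{gen} produces infinitely many disjoint Lagrangian copies of
$Y_{0,2}=\R P^3$. We have not determined whether there are also Lagrangian
spheres of arbitrarily small displacement energy.

Our construction does not apply when $[\omega]$ is rational. By Proposition
\ref{Pnec}, the displacement energies of Lagrangian 3-spheres in a closed $M$
are then bounded away from 0. Whether a closed 6-manifold with rational
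symplectic class, such as the quintic 3-fold, can contain infinitely many
disjoint Lagrangian spheres is not decided here.

\end{document}
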